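\documentclass[11pt,reqno]{amsart}
\usepackage{amsfonts,amsmath,amssymb}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\G}{\Gamma}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\ddb}{i\partial\overline\partial}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}

\begin{document}
\title{Limits of analytic sets and nonlaminar currents on real hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every smooth real hypersurface whose Levi form has at least $p$ eigenvalues of each sign is locally a limit of closed complex analytic sets of dimension $p$. If it is real analytic, it is also locally the support of a closed positive current of bidimension $(p,p)$. For a nondegenerate Levi form the condition is necessary. As an application, the cluster set conjecture of Diederich and Pinchuk holds for a connected real analytic hypersurface of finite type in $\C^n$, $n\ge3$, if and only if the hypersurface is pseudoconvex.
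\end{abstract}

\maketitle

\section{Introduction}

A real hypersurface in $\C^n$ may contain a complex analytic set, it may contain a limit of such sets, or it may support a closed positive current. In the Levi-flat case all three are governed by the leaves. Closed positive currents of bidegree $(1,1)$ are then integrals of leaves, by Demailly \cite{D1} near regular points and by Pinchuk, Shafikov and Sukhov \cite{PSS} near a class of nondicritical singularities. At the opposite end are the real analytic hypersurfaces of finite type, which contain no complex curve. Diederich and Pinchuk \cite[Section 6]{DP} conjectured that a real analytic CR manifold of finite type cannot even contain the cluster set of a sequence of closed analytic sets of positive dimension. The problem comes from the reflection principle, where one has to pass to the limit in families of sets built from Segre varieties. They proved the conjecture for hypersurfaces in $\C^2$ and in some other cases; see also \cite[Section 3]{SV}. The present paper shows that limits and currents are controlled by the Levi form, whether or not the hypersurface contains a curve.

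Our main result (Theorem \ref{MainTheo}) states that {\it every} smooth hypersurface whose Levi form has at least $p$ eigenvalues of each sign is locally a limit of closed analytic sets of dimension $p$. For a nondegenerate Levi form this is an exact converse to the maximum principle. It settles the question of Diederich and Pinchuk for each hypersurface of finite type in $\C^n$, $n\ge 3$: the conjecture is true for the pseudoconvex ones and false for all the others (Theorem \ref{Char}). We then prove that, under the same condition on the Levi form, a real analytic hypersurface is locally the support of a closed positive current of bidimension $(p,p)$ with real analytic density (Theorem \ref{Curr}). In the finite type case such a current is nowhere laminar, so the structure theorems of \cite{D1,PSS} have no analogue there.

Limits of analytic sets without analytic structure go back to Stolzenberg and Wermer, see \cite{We,Po}. Those sets are constructed for the purpose, whereas here the limit is a given smooth hypersurface. Positive currents that are only $\partial\overline\partial$-closed are known to exist without integrability assumptions, see Sibony \cite{Si}. Our construction uses the Riemann--Hilbert method of pushing the boundary \cite{FG,DDF1}, its higher dimensional versions with peak functions \cite{Lo,DDF2}, and Gaussian sections as in Donaldson \cite{Do}. The new ingredients are an eikonal equation, which lets us push the boundary along the hypersurface using only $p$ directions, and a barrier argument, which replaces the missing exhaustion function.

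\section{Real hypersurfaces in $\C^n$ and a model domain}

\subsection{The Levi form and the maximum principle}
Let $\Omega\subset\C^n$ be a domain and $\G=\{\rho=0\}\subset\Omega$, where $\rho$ is a real $C^\infty$ function with $d\rho\ne0$ on $\G$. When $\G$ is real analytic, we take $\rho$ real analytic. For a real function $u$ put
$$L_u(x;v)=\sum_{j,k}u_{z_j\overline z_k}(x)v_j\overline v_k .$$
The {\it Levi form} of $\G$ at $x$ is the restriction of $L_\rho(x;\cdot)$ to $H_x(\G)=T_x(\G)\cap iT_x(\G)$. If it has $a$ positive and $b$ negative eigenvalues, we put $\ind(x)=\min(a,b)$. We call $\G$ {\it pseudoconvex} if, possibly after replacing $\rho$ with $-\rho$, the Levi form is nonnegative at every point.

Let $A_\nu$ be closed subsets of an open set $W\subset \Omega$. Their {\it cluster set} $\cl(A_\nu)$ consists of the points of $W$ all of whose neighbourhoods meet infinitely many $A_\nu$. We say that the $A_\nu$ {\it converge} to $\G\cap W$ if $\cl(A_\nu)\subset\G$ and $\dist(x,A_\nu)\to0$ for every $x\in\G\cap W$.

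For $p\ge1$, a nonempty set $E\subset W$ is {\it of class $\mathcal E_p$} if it is either the cluster set of closed complex analytic subsets of $W$ of pure dimension $p$, or the support of a closed positive current of bidimension $(p,p)$ in $W$. For analytic sets and currents we refer to \cite{Ch,D}. The next lemma is well known, cf.\ \cite{FS}.

\begin{lemma}\label{max}
Let $E$ be of class $\mathcal E_p$ and $x\in E$. If $u$ is smooth near $x$ and $L_u(x;\cdot)$ has at least $n-p+1$ positive eigenvalues, then $u|_E$ does not have a strict local maximum at $x$.
\end{lemma}

\begin{proof}
Suppose that $u(x)=0$ and $u<0$ on $(E\cap\overline B)\setminus\{x\}$, where $B$ is a small ball centred at $x$. Write $\ddb u(x)=\omega-\omega_0$ with constant $(1,1)$-forms $\omega>0$, $\omega_0\ge0$ such that $\omega_0^p=0$. The form $\Phi=\sum_{j=0}^{p-1}\omega^j\wedge\omega_0^{p-1-j}$ is strongly positive, and $(\omega-\omega_0)\wedge\Phi=\omega^p$. Since $\omega^p$ is an interior point of the strongly positive cone, we may shrink $B$ so that $\ddb u\wedge\Phi-\omega^p/2$ is strongly positive on $B$.

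Choose $\varepsilon>0$ with $u<-\varepsilon$ on $E\cap\partial B$. Let $T$ be the given current, or $T=[A_\nu]$ for a suitable large $\nu$, so that $u<-\varepsilon$ on $\supp T\cap\partial B$ and $u>-\varepsilon$ somewhere on $\supp T\cap B$. Let $\chi$ be smooth and convex, with $\chi=0$ on $(-\infty,-\varepsilon]$ and $\chi'>0$ elsewhere. As $T$ is closed,
$$0=\int_BT\wedge\ddb\chi(u)\wedge\Phi\ge\frac12\int_B\chi'(u)\,T\wedge\omega^p>0,$$
a contradiction.
\end{proof}

\begin{cor}\label{nec}
Suppose that the Levi form of $\G$ is nondegenerate at $x$, and that $x\in E\subset\G$ with $E$ of class $\mathcal E_p$. Then $\ind(x)\ge p$.
\end{cor}

\begin{proof}
Otherwise we may assume that the Levi form has at least $n-p$ positive eigenvalues. Then $u=\rho+K\rho^2-\delta|z-x|^2$, with $K$ large and $\delta>0$ small, contradicts Lemma \ref{max}.
\end{proof}

\subsection{Hypersurfaces of finite type}
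A real analytic hypersurface is of {\it finite type} if it contains no germ of a complex curve. We use two results of Diederich and Forn\ae ss \cite{DF}.

\begin{prop}\label{DFp}
{\rm (a)} A compact real analytic subset of $\C^n$ contains no germ of a complex curve.

{\rm (b)} Let $\G$ be real analytic and pseudoconvex, and let $N\subset\G$ be a real analytic CR submanifold. Suppose that at every $x\in N$ the Levi form of $\G$ vanishes on some nonzero vector of $H_x(N)$. Then $\G$ contains a germ of a complex curve.
\end{prop}

Part (b) has the following standard consequence.

\begin{cor}\label{psc}
A pseudoconvex real analytic hypersurface of finite type contains no set of class $\mathcal E_p$, $p\ge1$.
\end{cor}

\begin{proof}
Suppose that $E\subset\G$ is such a set and that the Levi form is nonnegative. Choose a real analytic submanifold $N\subset\G$ of least dimension such that $\varnothing\ne E\cap U\subset N$ for some open set $U$. Shrinking $U$, we may assume that $N$ is connected and is defined in $U$ by real analytic functions $r_1=\rho,r_2,\dots,r_k$ with independent differentials. No proper real analytic subset of $N$ contains $E\cap U$. Indeed, we could otherwise stratify it and replace $N$ with a stratum of maximal dimension among those meeting $E\cap U$.

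The vectors of $H_x(N)$ on which the Levi form of $\G$ vanishes form the intersection of $H_x(N)$ with the kernel of this form. Hence the points where this space is nonzero form a real analytic subset of $N$. It is a proper subset by Proposition \ref{DFp}(b), applied to an open part of $N$ which is CR. So there is $x\in E\cap U$ such that $L_\rho(x;\cdot)$ is positive definite on $H_x(N)=\bigcap\ker\partial r_j$. For large $K$ and small $\delta>0$, the function $\rho+K\sum r_j^2-\delta|z-x|^2$ is strictly plurisubharmonic near $x$ and has a strict local maximum on $E$ at $x$. This contradicts Lemma \ref{max}.
\end{proof}

In $\C^2$ the Levi form of a hypersurface of finite type can change sign. In higher dimension it cannot do so while staying semidefinite.

\begin{lemma}\label{sign}
Let $\G\subset\C^n$, $n\ge3$, be a connected real analytic hypersurface of finite type. If $\ind(x)=0$ for every $x\in\G$, then $\G$ is pseudoconvex.
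\end{lemma}

\begin{proof}
Suppose not. Then the trace of the Levi form is a real analytic function on $\G$ taking both signs. A real analytic set of codimension two does not disconnect $\G$. Hence near some point the trace equals $s^k$ times a nonvanishing function, where $k$ is odd and $s$ is real analytic on $\G$ with $ds\ne0$. Put $N=\{s=0\}$ and $H=H(\G)$. Since $N$ is not a complex hypersurface, we may move the point along $N$ so that $ds|_H\ne0$.

Let $\theta$ be the real analytic 1-form on $\G$ with kernel $H$ such that $d\theta(v,iv)=L_\rho(\cdot\,;v)$ on $H$. The entries of a semidefinite matrix are bounded by the modulus of its trace, so the Levi form is divisible by $s^k$. Replacing $s$ with $-s$ if necessary, we get
$$d\theta=s^k\ell+\theta\wedge\gamma,$$
where $\ell|_H$ is a nonnegative and nowhere zero $(1,1)$-form. Differentiate, restrict to $H$ and divide by $s^{k-1}$. This gives $ds\wedge\ell=0$ on $H$ at the points of $N$. There $\ell|_H$ is therefore decomposable, and its kernel is a complex subspace of $\ker ds$. Thus along $N$ we have $\ell|_H=ds\wedge\nu$, where the 1-form $\nu$ is chosen so that $\nu|_H$ is a nonvanishing multiple of $v\mapsto ds(iv)$ near $N$. Changing $\gamma$, we can write
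$$d\theta=s^k\,ds\wedge\nu+s^{k+1}\ell_1+\theta\wedge\gamma .$$
Differentiating again, restricting to $H$ and dividing by $s^k$, we obtain
$$ds\wedge\big((k+1)\ell_1-d\nu+\nu\wedge\gamma\big)=0\quad\text{on $H$ along $N$.}$$

Let $\mathcal K=H\cap\ker ds\cap\ker\nu$, a complex subbundle of rank $n-2\ge1$. The last identity shows that $d\nu=(k+1)\ell_1$ on $\mathcal K$ along $N$. On $\mathcal K$ we have $s\ell_1=\ell\ge0$ for both signs of $s$. Hence $\ell_1$, and with it $d\nu$, vanishes on $\mathcal K$ along $N$. So does $d\theta$. As $\mathcal K$ is defined in $TN$ by $\theta=\nu=0$, it is integrable by the Frobenius theorem. Its leaves are complex manifolds of positive dimension in $\G$, a contradiction.
\end{proof}

\subsection{The model domain}\label{model}
Fix $p\ge1$ and put $q=p-1$. The lattice $G=(\Z+i\Z)^q$ acts on $\C^q\times\C$ by
$$\lambda:(z,t)\mapsto\big(z+\lambda,\ t\,e^{-2\pi z\cdot\overline\lambda-\pi|\lambda|^2}\big),\qquad z\cdot\overline\lambda=\sum z_j\overline\lambda_j .$$
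The quotient $Y$ is a complex manifold of dimension $p$. It is the total space of the dual of an ample line bundle $\mathcal L$ on the torus $\C^q/G$, and invariant holomorphic functions $t^k\vartheta(z)$ correspond to sections of $\mathcal L^k$, see \cite{Mu}. Let $Y_0=\{t=0\}$. The function $h=|t|e^{\pi|z|^2}$ is well defined on $Y$, and $h^2$ is strictly plurisubharmonic on $Y\setminus Y_0$. Put
$$D=\{h<1\},\qquad\Sigma=\{h=1\}.$$
Then $\overline D$ is a compact connected manifold with boundary $\Sigma$. The formula $\Phi_m(z,t)=(mz,t^{m^2})$ defines holomorphic self-maps of $Y$ with $h\circ\Phi_m=h^{m^2}$. We fix a Riemannian metric on $Y$. For $p=1$ the space $\C^q$ is a point and $D$ is the unit disc; everything below applies to this case as well.

\begin{lemma}\label{theta}
There are arbitrarily small $\kappa>0$ for which one can find holomorphic maps $\Theta_m=(\Theta_{m,1},\dots,\Theta_{m,p}):Y\to\C^p$, $m=1,2,\dots$, with the following properties.
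\begin{itemize}
\item[(a)] $|\Theta_m|\le1$ on $\overline D$, $|\Theta_m|\ge\kappa$ on $\Sigma$, and $\Theta_m\to0$ uniformly on compact subsets of $D$.
\item[(b)] The supremum of the diameters of paths in $\{y\in\overline D:\re\Theta_{m,p}(y)<-\kappa^6\}$ tends to $0$ as $m\to\infty$.
\item[(c)] For every continuous function $v$ on $\overline D$ and every $j$ there are holomorphic functions $g_m$ on $Y$, vanishing on $Y_0$, such that $g_m-v\Theta_{m,j}\to0$ uniformly on $\overline D$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) By the theorem of Lefschetz, $\mathcal L^3$ is very ample. By Bertini's theorem it has $q$ sections whose divisors meet transversally in a nonempty finite set. Let $\mathcal Z\subset\C^q$ be the preimage of this set, and let $\Theta':Y\to\C^q$ be the corresponding map, homogeneous of degree 3 in $t$. Then $|\Theta'|\ge c\dist(z,\mathcal Z)$ on $\Sigma$.

For $a\in\C^q$ put $\psi_a(z,t)=te^{2\pi z\cdot\overline a-\pi|a|^2}$, so that $|\psi_a|=he^{-\pi|z-a|^2}$. An element $\lambda\in G$ transforms $\psi_a$ into a unimodular multiple of $\psi_{a-\lambda}$. Summing the translates of $\psi_a^k$, with $a$ in a set of representatives of $\mathcal Z/G$, we get a holomorphic function on $Y$,
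$$\Theta''=\sum_{a\in\mathcal Z}c_a\psi_a^k,\qquad|c_a|=1 .$$
Fix $d>0$ such that the closed balls of radius $d$ about the points of $\mathcal Z$ are disjoint. The terms with $|z-a|\ge d$ have total modulus at most $\gamma_kh^k$, where $\gamma_k=Ce^{-\pi kd^2}$. Here and in the next two estimates the constants do not depend on $k$. Thus $|\Theta''|\le Ch^k$. For large $k$, at the points of $\Sigma$ with $\dist(z,\mathcal Z)\le k^{-1/2}$ we have $|\Theta''|\ge e^{-\pi}-\gamma_k$. At the other points of $\Sigma$ we have $|\Theta'|\ge ck^{-1/2}$.

Hence there are constants $C'\ge1$ and $c'>0$ such that, for all large $k$, the map $\Theta=(\Theta',\Theta'')/C'$ satisfies $|\Theta|\le h$ on $\overline D$ and $|\Theta|\ge\kappa:=c'k^{-1/2}$ on $\Sigma$. Fix any $k$ so large that also $\gamma_k<\kappa^6$, and put $\Theta_m=\Theta\circ\Phi_m$. This proves (a).

\smallskip
(b) Lift such a path to a path $(z(s),t(s))$ with $z(0)$ in the unit cube. Since $\re\Theta''\circ\Phi_m<-\gamma_k$ along it, $mz(s)$ stays within distance $d$ of a single point $a\in\mathcal Z$, and the term $c_a\psi_a^k\circ\Phi_m$ has negative real part. Therefore $z(s)$ varies by at most $2d/m$, and a continuous branch of
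$$m^2\arg t(s)+2\pi m\im(z(s)\cdot\overline a)$$
varies by at most $\pi/k$. As $|a|=O(m)$, it follows that $\arg t(s)$ varies by $O(1/m)$. Finally, $\kappa^6<|\Theta_m|\le h^{m^2}$ gives $1-h=O(m^{-2})$ along the path. So its diameter is $O(1/m)$.

\smallskip
(c) By (a), $\limsup_m\sup_{\overline D}|v\Theta_{m,j}|\le\sup_\Sigma|v|$. It is therefore enough to treat a family of functions $v$ whose restrictions to $\Sigma$ span a dense subspace of $C(\Sigma)$. By Fej\'er's theorem in the variable $\arg t$, we can take $v=\chi(h)t^lb(z)$. Here $l\in\Z$, $b$ is continuous, $t^lb(z)$ is invariant, and $\chi$ is a continuous function vanishing near $0$ with $\chi(1)=1$.

Write $\Theta_{m,j}=t^K\vartheta_m(z)$, where $K=K(m)\to\infty$, and put $\mu=K+l$. Then $|\vartheta_m(z)|\le e^{\pi K|z|^2}$ and $|b(z)|\le Ce^{\pi l|z|^2}$. For large $m$ consider the Bargmann projection
$$b_m(z)=(2\mu)^q\int_{\C^q}b(w)\vartheta_m(w)\,e^{2\pi\mu(z-w)\cdot\overline w}\,dV(w).$$
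This is an entire function, and the substitution $w\mapsto w+\lambda$ shows that $g_m=t^\mu b_m(z)$ is invariant. If $b(w)$ is replaced with $1$, the same expression equals $\vartheta_m(z)$, by the mean value property on spheres centred at $z$; the integral converges absolutely since $K<2\mu$. Consequently, on $\overline D$,
$$|g_m-t^\mu b\,\vartheta_m|\le(2\mu)^q\int_{\C^q}|b(w)-b(z)|\,e^{-\pi l|w|^2}e^{-\pi\mu|z-w|^2}\,dV(w).$$
By invariance it suffices to consider $z$ in the unit cube, and there the right side tends to $0$ uniformly. Also $|t^\mu b\,\vartheta_m-v\Theta_{m,j}|\le C|1-\chi(h)|h^\mu\to0$ uniformly on $\overline D$.
\end{proof}

\section{Characterization of limits of analytic sets for real hypersurfaces}

We now prove the main result.

\begin{theorem}\label{MainTheo}
Let $\G$ be a $C^\infty$ real hypersurface through the origin of $\C^n$, and suppose that $\ind(0)\ge p\ge1$. Then there exist a ball $W$ centred at the origin and closed complex analytic subsets $A_\nu\subset W$ of pure dimension $p$ which converge to $\G\cap W$.
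\end{theorem}

\begin{proof}
We find a ball $W$ such that, for every $x_0\in\G\cap W$ and every $\varepsilon>0$, some closed analytic subset of $W$ of pure dimension $p$ passes through $x_0$ and lies in $\{|\rho|<\varepsilon\}$. The theorem follows by taking $\varepsilon=1/\nu$ and the union of these sets over a finite $1/\nu$-net in $\G\cap W$. The construction takes four steps.

\smallskip

{\bf Step 1. The eikonal equation.}
By the Gram--Schmidt process there are smooth $(1,0)$ vector fields $Z_1,\dots,Z_{2p}$ near the origin with $Z_j\rho=0$, mutually orthogonal for $L_\rho$, and such that $L_\rho(x;Z_j)=1$ for $j\le p$ and $L_\rho(x;Z_j)=-1$ for $j>p$. For real covectors $\xi$ put
$$F(x,\xi)=\sum_{j\le p}|\xi(Z_j(x))|^2-\sum_{j>p}|\xi(Z_j(x))|^2 .$$
Let $\xi_0$ be a real covector at $0$ which equals 1 on $Z_1$ and $Z_{p+1}$, and $0$ on the other $Z_j$. Then $F(0,\xi_0)=0$, and the characteristic vector $X=F_\xi(0,\xi_0)=2\re(Z_1-Z_{p+1})(0)$ is not zero. Let $P$ be the real hyperplane orthogonal to $X$, and let $\operatorname{pr}$ be the orthogonal projection onto $P$. The Cauchy problem
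$$F(x,d\tau)=0,\qquad\tau|_P=\xi_0(x)+K|x|^2,\qquad d\tau(0)=\xi_0$$
is noncharacteristic. So for each $K$ it has a smooth real solution near the origin \cite[Section 3.2]{Ev}.

Differentiating the equation at $0$, we see that the real Hessian of $\tau$ at $0$ satisfies $\operatorname{Hess}\tau(X,\cdot)=-F_x(0,\xi_0)$, which does not depend on $K$. Therefore
$$\operatorname{Hess}\tau(v,v)\ge2K|\operatorname{pr}v|^2-C|v|^2$$
with $C$ independent of $K$. Since $|\operatorname{pr}v|^2+|\operatorname{pr}(iv)|^2\ge|v|^2$, we can fix $K$ so large that $\tau$ is strictly plurisubharmonic near $0$. The forms $\partial\rho$ and $\partial\tau$ are independent there, because $Z_1\rho=0$ and $Z_1\tau\ne0$.

The vectors $(Z_j\tau)_{j\le p}$ and $(Z_{p+j}\tau)_{j\le p}$ of $\C^p$ have the same nonzero length. Hence near $0$ there is a smooth unitary matrix $(u_{jk})$ such that the $p$ independent fields $Z_j+\sum_ku_{jk}Z_{p+k}$ annihilate $\tau$. They also annihilate $\rho$, and $L_\rho$ vanishes on their span. Choosing an orthonormal basis of the span, we obtain linear isometries $e(x):\C^p\to\C^n$, smooth in $x$, such that
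\begin{equation}\label{null}
\partial\rho(e(x)\zeta)=\partial\tau(e(x)\zeta)=0,\qquad L_\rho(x;e(x)\zeta)=0,\qquad\zeta\in\C^p .
\end{equation}

\smallskip

{\bf Step 2. A family of small complex balls.}
As $\partial\rho$ and $\partial\tau$ are independent, there is a $\C^n$-valued quadratic form $Q(x,\zeta)$ in $\zeta$, smooth in $x$, such that
$$\partial u(Q(x,\zeta))=-\frac12\sum_{j,k}u_{z_jz_k}(x)\,(e(x)\zeta)_j(e(x)\zeta)_k\qquad\text{for $u=\rho$ and $u=\tau$.}$$
Put
$$\Psi(x,\zeta)=x+e(x)\zeta+Q(x,\zeta),\qquad a(x)=e(x)^*x\in\C^p .$$
We claim that there are constants $R_0,r_0\in(0,1)$ and $c_1,C_1>0$ such that, for $|x|\le R_0$ and $|\zeta|\le r_0$,
\begin{align}
|\rho(\Psi(x,\zeta))-\rho(x)|&\le C_1|\zeta|^3,\label{e1}\\
\tau(\Psi(x,\zeta))&\ge\tau(x)+c_1|\zeta|^2,\label{e2}\\
|\Psi(x,\zeta)|^2&\ge|x|^2+2\re\langle\zeta,a(x)\rangle .\label{e3}
\end{align}
Indeed, for $u=\rho,\tau$ Taylor's formula and \eqref{null} give
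$$u(\Psi(x,\zeta))=u(x)+L_u(x;e(x)\zeta)+O(|\zeta|^3),$$
which implies \eqref{e1} and \eqref{e2}. The difference of the two sides of \eqref{e3} is $|e(x)\zeta+Q|^2+2\re\langle Q,x\rangle$. This is nonnegative when $x$ and $\zeta$ are small, since $|Q|\le C|\zeta|^2$.

We take $R_0$ and $r_0$ so small that these values of $\Psi$ stay in a compact subset of the domain of $\rho$ and $\tau$. We extend the coefficients of $e$ and $Q$ continuously from $\{|x|\le R_0\}$ to $\C^n$. Set $W=\{|x|<R_0/2\}$.

\smallskip

{\bf Step 3. Pushing the boundary.}
We use the notation of Section \ref{model} and fix a point $o\in Y_0$. For a holomorphic map $f:Y\to\C^n$ and $R>|f(o)|$, let $V(f,R)$ be the connected component of $\{y\in\overline D:|f(y)|<R\}$ containing $o$. It is open in $\overline D$ and path connected. Fix $\kappa<1$ and $\Theta_m$ as in Lemma \ref{theta}, with $\kappa^3\le r_0$.

\begin{lemma}\label{push}
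Let $f:Y\to\C^n$ be holomorphic and let $0<R'<R\le R_0$ satisfy $R'^2=R^2-9\kappa^9>|f(o)|^2$. Then there is a holomorphic map $g:Y\to\C^n$ with $g(o)=f(o)$ such that
\begin{itemize}
\item[(i)] $|\rho\circ g-\rho\circ f|\le2C_1\kappa^9$ on $V(f,R)$;
\item[(ii)] $\tau\circ g\ge\tau\circ f+c_1\kappa^8/2$ on $V(f,R)\cap\Sigma$;
\item[(iii)] $V(g,R')\subset V(f,R)$.
\end{itemize}
\end{lemma}

The point of the lemma is (iii). The map is moved by about $\kappa^3$, while the radius decreases only by about $\kappa^9$.

\begin{proof}
Choose a regular value $c\in(R^2-\kappa^9,R^2)$ of $|f|^2$ on $\Sigma$. The set $S=\{y\in\Sigma:|f(y)|^2=c\}$ is empty or is a compact manifold of real dimension $2p-2$. Let $\mathbf e$ be the last vector of the standard basis of $\C^p$. The set $\{a(f(y))+s\mathbf e:y\in S,\ s\in\R\}$ has measure zero in $\C^p$. Choose $a_0$ outside it with $|a_0|<\kappa^6$. Then $\tilde a=a\circ f-a_0$ omits the real line $\R\mathbf e$ on a closed neighbourhood $O\subset\{|f|<R\}$ of $S$ in $\overline D$. Note that $|\tilde a|\le2$ on $O$.

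The unit sphere of $\C^p$ with the point $-\mathbf e$ removed is homeomorphic to $\R^{2p-1}$. By Tietze's theorem, $\tilde a/|\tilde a|$ extends from $O$ to a continuous map of $\overline D$ into this punctured sphere. The bundle $\mathrm U(p)\to S^{2p-1}$, $U\mapsto U\mathbf e$, has a section over it. Thus there is a continuous map $U:\overline D\to\mathrm U(p)$ with $U\mathbf e=\tilde a/|\tilde a|$ on $O$. Define
$$\varphi_m(y)=\Psi\big(f(y),\ \kappa^3U(y)\Theta_m(y)\big),\qquad y\in\overline D .$$
Each component of $\varphi_m-f$ is a finite sum of terms $v\Theta_{m,j}$ and $v\Theta_{m,j}\Theta_{m,k}$, with $v$ continuous and independent of $m$. The functions $\Theta_{m,k}$ are holomorphic and uniformly bounded on $\overline D$. So Lemma \ref{theta}(c) gives holomorphic maps $g_m:Y\to\C^n$ with $g_m(o)=f(o)$ and $g_m-\varphi_m\to0$ uniformly on $\overline D$. We show that $g=g_m$ works for large $m$.

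We have $|\kappa^3U\Theta_m|\le\kappa^3$ on $\overline D$ and $|\kappa^3U\Theta_m|\ge\kappa^4$ on $\Sigma$. Hence (i) and (ii) follow from \eqref{e1} and \eqref{e2}.

To prove (iii), choose $\eta\in(0,\kappa^9)$ so small that $c+\eta<R^2$ and that the compact set
$$\mathcal B=\{y\in\overline D:c-\eta\le|f(y)|^2\le c+\eta\}$$
meets $\Sigma$ only in the interior of $O$. On $O$ we have $\langle U\Theta_m,\tilde a\rangle=|\tilde a|\Theta_{m,p}$. Thus, at the points of $\mathcal B\cap O$ where $\re\Theta_{m,p}\ge-\kappa^6$, inequality \eqref{e3} gives
$$|\varphi_m|^2\ge|f|^2+2\kappa^3\big(|\tilde a|\re\Theta_{m,p}-|a_0|\big)\ge c-\eta-6\kappa^9>R^2-8\kappa^9 .$$
The set $\mathcal B\setminus O$ is relatively compact in $D$, so $\varphi_m\to f$ uniformly on it. It follows that for large $m$
\begin{equation}\label{barrier}
\mathcal B\cap\{|g_m|<R'\}\subset\{\re\Theta_{m,p}<-\kappa^6\}.
\end{equation}

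Suppose that (iii) fails for $g_m$. Then a path in $\overline D\cap\{|g_m|<R'\}$ joins $o$ to a point where $|f|\ge R$. Since $|f(o)|^2<R'^2<c-\eta$, this path contains a subpath in $\mathcal B$ from $\{|f|^2=c-\eta\}$ to $\{|f|^2=c+\eta\}$. The distance between these two compact subsets of $\overline D$ is positive and independent of $m$. For large $m$ this contradicts \eqref{barrier} and Lemma \ref{theta}(b).
\end{proof}

\smallskip

{\bf Step 4. The iteration.}
Let $x_0\in\G\cap W$ and $\varepsilon>0$. Let $N$ be the least integer such that $Nc_1\kappa^8/2$ exceeds the oscillation of $\tau$ on $\{|x|\le R_0\}$. The constants $c_1$, $C_1$, $R_0$ do not depend on $\kappa$, so $N\kappa^9=O(\kappa)$. We can therefore take $\kappa$ so small that
$$9N\kappa^9<R_0^2/2,\qquad2C_1N\kappa^9<\varepsilon .$$
Put $R_j^2=R_0^2-9j\kappa^9$ for $0\le j\le N$. Starting from the constant map $f_0\equiv x_0$, apply Lemma \ref{push} $N$ times. We get holomorphic maps $f_j$ with $f_j(o)=x_0$, and decreasing sets $V_j=V(f_j,R_j)$.

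By (i), $|\rho\circ f_N|<\varepsilon$ on $V_N$. By (ii), at a point of $V_N\cap\Sigma$ we would have $\tau\circ f_N\ge\tau(x_0)+Nc_1\kappa^8/2$. This is impossible, as $|f_N|<R_0$ on $V_N$. Hence $V_N$ is a domain in $D$. Being a component of $\{y\in\overline D:|f_N|<R_N\}$, it is closed in that set. Since $\overline D$ is compact, the map
$$f_N:V_N\to\{|x|<R_N\}$$
is proper. Its fibres are compact analytic sets. They are discrete outside $Y_0$, by the maximum principle for the strictly plurisubharmonic function $h^2$. So $f_N$ has generic rank $p$. By Remmert's theorem, $f_N(V_N)$ is a closed irreducible analytic subset of dimension $p$ of the ball $\{|x|<R_N\}$. This ball contains $W$, and $f_N(V_N)\cap W$ is the required set.
\end{proof}

For $p=1$, the component of $V_N\cap f_N^{-1}(W)$ containing $o$ is simply connected by the maximum principle. So in this case the $A_\nu$ can be taken to be finite unions of proper holomorphic discs in $W$.

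We can now say for which hypersurfaces the conjecture of Diederich and Pinchuk holds.

\begin{theorem}\label{Char}
Let $\G$ be a connected real analytic hypersurface of finite type in a domain $\Omega\subset\C^n$, $n\ge3$. The following conditions are equivalent.
\begin{itemize}
\item[(a)] $\G$ is pseudoconvex.
\item[(b)] For every open $W\subset\Omega$ and every sequence of closed analytic subsets $A_\nu\subset W$ of pure dimension $p\ge1$ with $\cl(A_\nu)\ne\varnothing$, one has $\cl(A_\nu)\not\subset\G$.
\end{itemize}
If they fail, then a nonempty open part of $\G$ is itself a limit of closed complex curves.
\end{theorem}

\begin{proof}
Corollary \ref{psc} shows that (a) implies (b). If (a) fails, then $\ind(x)\ge1$ at some point by Lemma \ref{sign}, and Theorem \ref{MainTheo} applies with $p=1$.
\end{proof}

By Proposition \ref{DFp}(a), the theorem covers every bounded domain in $\C^n$, $n\ge3$, with connected smooth real analytic boundary. Such a domain is pseudoconvex if and only if its boundary satisfies (b). For an explicit case in every dimension $p$, consider the compact real algebraic set
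\begin{equation}\label{ex}
\im w=|z'|^2-|z''|^2+\big(|z'|^2+|z''|^2+|w|^2\big)^2,\qquad(z',z'',w)\in\C^p\times\C^p\times\C .
\end{equation}
It contains no complex curve. Near the origin it is a smooth hypersurface and a limit of $p$-dimensional analytic sets.

\section{Nonlaminar currents on hypersurfaces with indefinite Levi form}

The construction of Section 3 gives no control of the volumes of the sets $A_\nu$ near $\partial W$, so it does not produce a closed current in the limit. In the real analytic case we obtain one by a different argument.

\begin{theorem}\label{Curr}
Let $\G$ be a real analytic hypersurface through the origin of $\C^n$, and suppose that $\ind(0)\ge p\ge1$. Then in some neighbourhood $W$ of the origin there is a closed strongly positive current $T$ of bidimension $(p,p)$ with $\supp T=\G\cap W$. The coefficients of $T$ are real analytic multiples of the surface measure of $\G$.
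\end{theorem}

We shall use the linear Lefschetz isomorphism: if $\ell$ is a nondegenerate 2-form on a real vector space of dimension $2m$, then multiplication by $\ell^k$ maps $(m-k)$-forms bijectively onto $(m+k)$-forms. The passage from $\alpha$ to $\eta$ in Step 1 below is a variant of Rumin's second order operator \cite{Ru}.

\begin{proof}
Choose holomorphic coordinates $(z,s,w)\in\C^{2p}\times\C^{n-2p-1}\times\C$ in which $\G$ is given by $\im w=Q(z)+Q'(s)+\cdots$. Here
$$Q(z)=\sum_{j\le p}|z_j|^2-\sum_{j>p}|z_j|^2,$$
$Q'$ is a Hermitian form, and the dots are terms of weight at least 3, where $z$ and $s$ have weight 1 and $\re w$ has weight 2. After the substitution $(z,s,w)\mapsto(\varepsilon z,\varepsilon s,\varepsilon^2w)$ the equation becomes
\begin{equation}\label{scaled}
\im w=Q(z)+Q'(s)+\varepsilon R(z,s,\re w,\varepsilon)
\end{equation}
with $R$ real analytic. We treat $\sigma=(\varepsilon,s)$ as a parameter. Then \eqref{scaled} defines a real analytic family of hypersurfaces $\G_\sigma\subset\C^{2p+1}$ with the common coordinates $x=(z,\re w)$, and $\G_0$ is a quadric. All forms below are real analytic forms on $\G_\sigma$.

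\smallskip

{\bf Step 1. A reduction.}
Let $\theta$ be the restriction to $\G_\sigma$ of $2i\partial\rho_\sigma$, where $\rho_\sigma$ is the difference of the two sides of \eqref{scaled}. It is real, and $\theta,dz_j,d\overline z_j$ form a coframe. Let $\Lambda^{a,b}$ denote the forms of bidegree $(a,b)$ in $dz_j,d\overline z_j$. Then $d\theta\equiv\ell$ modulo $\theta$, where $\ell\in\Lambda^{1,1}$ is real and nondegenerate near the origin.

Let $\mathcal F$ be the ideal generated by the products of $p+1$ of the forms $dz_j,dw$. It is stable under $d$. The forms $dz_j,dw$ have the same span as $dz_j,\theta$. So $\mathcal F$ is the sum of the spaces $\Lambda^{a,b}$ with $a\ge p+1$ and $\theta\wedge\Lambda^{a,b}$ with $a\ge p$. Consequently:
\begin{itemize}
\item[(i)] the space of $2p$-forms is the direct sum of $\Lambda^{p,p}$ and the degree $2p$ parts of $\mathcal F$ and $\overline{\mathcal F}$;
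\item[(ii)] the degree $2p+1$ part of $\mathcal F\cap\overline{\mathcal F}$ is $\theta\wedge\Lambda^{p,p}$.
\end{itemize}
For a $(2p-1)$-form $\alpha$, let $P_\sigma\alpha$ be the $\Lambda^{p,p}$-component of $d\alpha$. Suppose that $\alpha$ is real and $P_\sigma\alpha=0$. By (i), $d\alpha=\psi+\overline\psi$ with a unique $\psi\in\mathcal F$. The form $\eta=i\,d\psi=-i\,d\overline\psi$ is real, closed, and belongs to $\mathcal F\cap\overline{\mathcal F}$. By (ii),
\begin{equation}\label{eta}
\eta=\theta\wedge\beta,\qquad\beta\in\Lambda^{p,p},\qquad d\eta=0 .
\end{equation}
We have to choose $\alpha$ so that $\beta$ is strongly positive.

\smallskip

{\bf Step 2. The quadric.}
Put $\omega_1=i\sum_{j\le p}dz_j\wedge d\overline z_j$ and $\omega_2=i\sum_{j>p}dz_j\wedge d\overline z_j$. On $\G_0$ we have $\theta=dw-2i\partial Q$ and $d\theta=2(\omega_1-\omega_2)$. Let
$$\beta_0=\sum_{j=0}^p\omega_1^j\wedge\omega_2^{p-j},\qquad\eta_0=\theta\wedge\beta_0 .$$
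Then $d\eta_0=2(\omega_1^{p+1}-\omega_2^{p+1})=0$. The form $\beta_0-2^{-p}(\omega_1+\omega_2)^p$ is strongly positive, so $\beta_0$ is an interior point of the strongly positive cone.

Polynomial forms on $\G_0$ can be written in the independent variables $z,w,\overline z$. Grade them by the total degree in $\overline z,d\overline z$; this grading is preserved by $d$. The homogeneous components $\eta^{(k)}$ of $\eta_0$ are closed, lie in $\mathcal F$, and have degree $k\ge p\ge1$. Let $\iota$ be contraction with $\sum\overline z_j\,\partial/\partial\overline z_j$, taken at fixed $z,w$. It preserves $\mathcal F$, and $d\,\iota\eta^{(k)}=k\eta^{(k)}$. Hence there is a polynomial form $\psi_0\in\mathcal F$ with $i\,d\psi_0=\eta_0$. As $\eta_0$ is real, $\psi_0+\overline\psi_0$ is closed. So it equals $d\alpha_0$ for a real polynomial form $\alpha_0$. Thus $P_0\alpha_0=0$, and Step 1 applied to $\alpha_0$ gives $\beta=\beta_0$.

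\smallskip

{\bf Step 3. Perturbation.}
We now regard $\Lambda^{a,b}$ also as the space of forms with constant coefficients, and mark real forms by a subscript $\R$. Put $\ell_0=2(\omega_1-\omega_2)$. By the Lefschetz isomorphism, multiplication by $\ell$ is injective on $\Lambda^{p-1,p-1}$. Fix a complement $\mathcal G$ of $\ell_0\wedge\Lambda_\R^{p-1,p-1}$ in $\Lambda_\R^{p,p}$. For $(x,\sigma)$ near the origin, the projection $\Pi$ onto $\mathcal G$ along $\ell\wedge\Lambda_\R^{p-1,p-1}$ is well defined and real analytic.

We have
\begin{equation}\label{surj}
\Lambda^{p,p}=\ell_0\wedge\Lambda^{p-1,p-1}+dz_1\wedge\Lambda^{p-1,p}+d\overline z_1\wedge\Lambda^{p,p-1}.
\end{equation}
Indeed, modulo the last two terms this asserts that $\ell_0$ maps the $(p-1,p-1)$-forms onto the $(p,p)$-forms on $\{z_1=0\}=\C^{2p-1}$, which is again the Lefschetz isomorphism. Let $x_1=\re z_1$. By \eqref{surj}, there is a linear map $S:\mathcal G\to(\Lambda^{p-1,p}\oplus\Lambda^{p,p-1})_\R$ such that, at $(x,\sigma)=0$,
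$$\Pi\big((dx_1\wedge Sg)^{p,p}\big)=g,\qquad g\in\mathcal G .$$

Consider the following problem for a function $u(x,\sigma)$ with values in $\mathcal G$:
$$\Pi P_\sigma(\alpha_0+Su)=0,\qquad u|_{x_1=0}=0 .$$
This is a square linear system of first order with real analytic coefficients. The coefficient of $\partial u/\partial x_1$ is the identity at the origin. By the Cauchy--Kovalevskaya theorem it has a unique real analytic solution near $(x,\sigma)=0$. Since $P_0\alpha_0=0$, uniqueness gives $u(x,0)=0$.

Now $P_\sigma(\alpha_0+Su)=-\ell\wedge\gamma$ for a unique real $\gamma\in\Lambda^{p-1,p-1}$, which is real analytic in $(x,\sigma)$ and vanishes for $\sigma=0$. As $P_\sigma(\theta\wedge\gamma)=\ell\wedge\gamma$, the form $\alpha_\sigma=\alpha_0+Su+\theta\wedge\gamma$ satisfies $P_\sigma\alpha_\sigma=0$. Step 1 gives closed forms $\eta_\sigma=\theta\wedge\beta_\sigma$, real analytic in $(x,\sigma)$, with $\beta_\sigma=\beta_0$ for $\sigma=0$. Hence $\beta_\sigma$ lies in the interior of the strongly positive cone for all $(x,\sigma)$ near the origin.

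\smallskip

{\bf Step 4. The current.}
Fix a small $\varepsilon>0$, so that \eqref{scaled} is an equation of $\G$ in rescaled coordinates. For small $\delta>0$ let $W$ be given by $|z|<\delta$, $|s|<\delta$, $|\re w|<\delta$. Orient $\G_\sigma$ by $\theta\wedge(\omega_1+\omega_2)^{2p}$. For a test form $\varphi$ of degree $2p$ in $W$ put
$$T(\varphi)=\int_{|s|<\delta}\Big(\int_{\G_{(\varepsilon,s)}}\eta_{(\varepsilon,s)}\wedge\varphi\Big)\,dV(s),$$
with no outer integral if $n=2p+1$. This current is closed by \eqref{eta}. The form $\theta\wedge\beta_\sigma\wedge\varphi$ depends only on the restriction of $\varphi$ to the complex tangent spaces of $\G_\sigma$, and only on the $(p,p)$-part of this restriction. So $T$ has bidimension $(p,p)$. Since $\beta_\sigma$ is strongly positive and nowhere zero, $T$ is strongly positive with support $\G\cap W$. Its density is real analytic by construction.
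\end{proof}

A current of bidimension $(p,p)$ is called {\it woven} if it is an integral, with respect to a positive measure, of currents of integration over pieces of $p$-dimensional complex manifolds. Laminar currents are woven. Almost all of these pieces lie in the support of the current. Thus a current supported on a hypersurface of finite type is not woven in any open set meeting its support. This applies, for example, to the current that Theorem \ref{Curr} provides on the algebraic hypersurface \eqref{ex}. Corollary \ref{psc}, Lemma \ref{sign} and Theorem \ref{Curr} give the counterpart of Theorem \ref{Char} for currents.

\begin{cor}
A connected real analytic hypersurface of finite type in $\C^n$, $n\ge3$, is pseudoconvex if and only if no open part of it supports a nonzero closed positive current of bidimension $(p,p)$ with $p\ge1$.
\end{cor}

Finally, Corollary \ref{nec} together with Theorems \ref{MainTheo} and \ref{Curr} determines all possible dimensions at a nondegenerate point.

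\begin{cor}
Let $\G$ be a real analytic hypersurface whose Levi form is nondegenerate at $x$, and let $p\ge1$. The following conditions are equivalent.
\begin{itemize}
\item[(a)] The Levi form at $x$ has at least $p$ eigenvalues of each sign.
\item[(b)] Near $x$, $\G$ is a limit of closed analytic sets of pure dimension $p$.
\item[(c)] Near $x$, $\G$ is the support of a closed positive current of bidimension $(p,p)$.
\item[(d)] The point $x$ belongs to a set of class $\mathcal E_p$ contained in $\G$.
\end{itemize}
The equivalence of {\rm (a)}, {\rm (b)} and {\rm (d)} holds for $C^\infty$ hypersurfaces as well.
\end{cor}

At degenerate points, (a) still implies the other conditions, but it is not necessary, as Levi-flat hypersurfaces show. We do not determine the possible values of $p$ at such points.

\end{document}
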